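# Abstract simplicity and non-linearities of Kac–Moody groups over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.—** We prove that the commutator subgroup of a minimal split Kac–Moody group of indecomposable indefinite type and rank at least three is simple modulo its center, over every field. The proof is combinatorial and uses no lattice property. We also determine, in all ranks and over all fields, which split groups of indefinite type are linear modulo their center. They form an explicit family of rank two, realized by matrices over twisted Laurent polynomials.

## Introduction

We prove two theorems on the minimal Kac–Moody groups of J. Tits [Tit87]. Throughout, $A$ is an indecomposable generalized Cartan matrix of indefinite type and of size $r$, and $k$ is a field. We denote by $\Lambda$ the simply connected split Kac–Moody group of type $A$ over $k$, by $Z$ its center and by $\Lambda'$ its commutator subgroup. For any other root datum, the subgroup generated by the root groups is a central quotient of $\Lambda$.

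**Theorem A.—** *Let $r\ge3$ and let $k$ be any field. Every normal subgroup of $\Lambda$ is central or contains $\Lambda'$, and $\Lambda'/Z(\Lambda')$ is simple. Moreover $\Lambda'=\Lambda$ if $|k|\ge4$, and $[\Lambda:\Lambda']\le|k|^r$ otherwise.*

The second theorem answers the linearity question in every rank.

**Theorem B.—** *The group $\Lambda/Z$ is linear over some field if and only if the following three conditions hold.*

*(a) We have $A=\begin{pmatrix}2&-m\\-n&2\end{pmatrix}$, and $k$ is a finite field $\mathbf F_q$, say of characteristic $p$.*

*(b) Either $\min(m,n)\ge2$ or $p$ divides $mn$.*

*(c) For some integers $i,j$ we have $m\equiv p^i+p^j$ and $n\equiv p^{-i}+p^{-j}$ modulo $q-1$.*

B. Rémy [Rém04] proved non-linearity for generic Kac–Moody groups with right-angled Fuchsian buildings over large enough finite fields, and asked whether some infinite Kac–Moody groups are simple. P.-E. Caprace and Rémy [CR09] then proved Theorem A for $k=\mathbf F_q$ when $\Lambda$ is a lattice of the product of its two buildings, for instance when $q\ge r$. Their proof rests on a normal subgroup theorem for lattices. It leaves open the small finite fields, and among infinite fields it reaches only algebraic extensions of finite fields. To our knowledge no case of Theorem A was known in characteristic zero, for example for $E_{10}$ over $\mathbf Q$ or $\mathbf C$. The simplicity theorems of [CER08] and [Mar14] concern completions of $\Lambda$.

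Non-linearity was known over infinite fields [Cap09], over finite fields when $r\ge3$ [CR09], and in rank two with non-trivial commutation relations [CR12]. We include short proofs of these cases. The new part of Theorem B is the remaining case, where (a) and (b) hold. Linear examples were known there when $A$ is congruent modulo $q-1$ to an affine matrix; see [CR12] and [Mar19]. Condition (c) gives further examples, such as $m=n=3$ over $\mathbf F_4$, and shows that there are no others.

These examples are residually finite, so the hypothesis $r\ge3$ cannot be removed from Theorem A. We do not decide whether all the non-linear groups of rank two are virtually simple modulo their center. For known cases, see [CR12] and [MR12].

Here is the idea behind Theorem A. To a half-apartment $\theta$ we attach the group $K_\theta$ generated by the root groups of all half-apartments inside $\theta$. Every root group centralizes some $K_\theta$. The main point is that two conjugates of $K_\theta$ whose half-apartments share a deep enough chamber have a third conjugate in their intersection. We find it by walking through the building so as to go deeper for both groups at once. A non-central normal subgroup $N$ is chamber-transitive, so modulo $N$ any finite number of conjugates of $K_\theta$ contain a common one. This forces $K_\theta$ to be central modulo $N$.

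Sect. 1 constructs well separated pairs of roots. Sect. 2 proves the intersection property. Sect. 3 proves Theorem A, and Sect. 4 proves Theorem B. In Sect. 1–3 we assume $r\ge3$, except in 1.A.1, 1.A.2 and 3.A. The symbol $\subset$ allows equality.

## 1. Separation theorem

We show that every root contains a much smaller one: no wall crosses both, and suitably oriented root groups on the two sides commute.

### 1.A. Roots and root groups

**1.A.1.** Let $(W,S)$ be the Weyl group, with length function $\ell$. *Root* means real root. A root $\alpha$ has a coroot $\alpha^\vee$ and a reflection $s_\alpha$, and $\alpha_s$ is the simple root attached to $s\in S$. We view the elements of $W$ as chambers. For $w\in W$ put
$$\alpha(w)=\operatorname{ht}(w^{-1}\alpha).$$
This is linear in $\alpha$. We identify the root $\alpha$ with the half-space $\{w:\alpha(w)>0\}$. The wall between $w$ and $ws$ is that of $w\alpha_s$, and we say that it *borders* these two chambers. Two roots *cross* if the four sets $\pm\alpha\cap\pm\beta$ are non-empty.

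We use the following standard facts [AB08], [Mar18].

**(R1)** The integers $\langle\alpha,\beta^\vee\rangle$ and $\langle\beta,\alpha^\vee\rangle$ have the same sign or both vanish. The roots cross if and only if the product of these integers is at most $3$. If $\alpha\supset\beta$, both integers are positive.

**(R2)** Roots are convex, and the distance between two chambers is the number of walls separating them. Reflecting $w$ in a wall which separates it from $w'$ decreases its distance to $w'$.

**1.A.2.** The group $\Lambda$ has a twin root datum, with root groups $U_\alpha\simeq(k,+)$, torus $T$ and Borel subgroups $B$ and $B_-$. It is generated by the $2r$ groups $U_{\pm\alpha_s}$. Its buildings are $X=\Lambda/B$ and $X_-=\Lambda/B_-$, and $U_\alpha$ fixes the chamber $wB$ when $w\in\alpha$. We recall the following [Tit87], [AB08, Ch. 8].

**(G1)** If $\alpha\supsetneq\beta$, then $[U_\alpha,U_\beta]$ lies in the group generated by the $U_\varphi$ for the roots $\varphi=a\alpha+b\beta$ with integers $a,b\ge1$.

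**(G2)** For either choice of sign in $\gamma=\pm w\alpha_s$, the $s$-panel of $wB$ is $U_\gamma wB\cup U_\gamma wsB$. The same holds with $B_-$ in place of $B$.

**(G3)** We have $\Lambda=\bigsqcup_{w\in W}B_-wB$ and $B_-\cap wBw^{-1}=U_{\gamma_1}\cdots U_{\gamma_l}T$. Here the $\gamma_i$ are the roots containing $w$ but not $1$, in the order in which any given minimal gallery from $1$ to $w$ enters them.

**(G4)** The kernel of the action on $X$ is $Z$, and $Z\subset T$ [CR09, 1.1].

**(G5)** If $\alpha$ and $\beta$ are disjoint and not opposite, then $U_\alpha$ and $U_\beta$ generate their free product (Tits; see [Rém04, 3.B]).

**1.A.3.** Since $r\ge3$, the Coxeter group $W$ is irreducible, infinite and non-affine. We quote two results on such groups.

- For every root $\alpha$ there is a root $\beta$ such that $s_\alpha s_\beta$ has infinite order [Hée93, Proposition 8.1].
- For any two disjoint non-opposite roots there is a root disjoint from both [CR09, Theorem 14].

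By the first, every root $\theta$ strictly contains a root $\beta$. Applying the second to $-\theta$ and $\beta$, we see that *every root contains two disjoint roots*. In particular there are three pairwise disjoint roots. Their reflections generate $\mathbf Z/2*\mathbf Z/2*\mathbf Z/2$ by ping-pong, so $W$ has exponential growth.

The next bound is a special case of a result of Niblo and Reeves [NR03].

**Lemma.—** *A family of pairwise crossing roots has at most $D=7^r$ members.*

*Proof.—* Choose at most $r$ members whose coroots span all the coroots of the family. The pairings of any member with these coroots lie in $[-3,3]$. If $\gamma$ and $\gamma'$ have the same pairings, then $\langle\gamma,\gamma'^\vee\rangle=\langle\gamma',\gamma^\vee\rangle=2$. So they do not cross, and $\gamma=\gamma'$. ∎

### 1.B. Roots inside a given root

**1.B.1. Lemma.—** *Let $\varepsilon,\varepsilon'$ be disjoint roots contained in a root $\theta$.*

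*(i) There is a root $\psi\subset\varepsilon$ with $\langle\varepsilon,\psi^\vee\rangle\ge8$ and $\langle\psi,\varepsilon^\vee\rangle\ge8$.*

*(ii) Let $\gamma$ be a root such that $\langle\gamma,\delta^\vee\rangle$ is bounded as $\delta$ ranges over the roots in $\theta$. Then $\langle\gamma,\varepsilon^\vee\rangle=0$.*

*Proof.—* Choose disjoint roots $\delta_1,\delta_2\subset\varepsilon'$ and put $\eta=s_{\delta_1}\delta_2\subset\delta_1$. The pairings between $\varepsilon,\delta_1,\delta_2$ are negative, so
$$\langle\eta,\varepsilon^\vee\rangle=\langle\delta_2,\varepsilon^\vee\rangle-\langle\delta_2,\delta_1^\vee\rangle\langle\delta_1,\varepsilon^\vee\rangle<\langle\delta_2,\varepsilon^\vee\rangle<0.$$
Likewise $\langle\varepsilon,\eta^\vee\rangle<\langle\varepsilon,\delta_2^\vee\rangle<0$. Hence $P=\langle\eta,\varepsilon^\vee\rangle\langle\varepsilon,\eta^\vee\rangle\ge5$.

Let $t=s_\varepsilon s_\eta$. Since $\varepsilon$ and $\eta$ are disjoint, we have $t^j\varepsilon\subset\varepsilon$ for $j\ge0$ and $-t^j\varepsilon\subset\eta$ for $j<0$. On the plane spanned by $\varepsilon^\vee$ and $\eta^\vee$, the element $t$ has determinant $1$ and trace $P-2\ge3$. So for any root $\gamma$, the sequence $u_j=\langle\gamma,t^j\varepsilon^\vee\rangle$ satisfies
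$$u_{j+1}=(P-2)u_j-u_{j-1}.$$
A solution bounded on $\mathbf Z$ vanishes, which gives (ii). For $\gamma=\varepsilon$ we have $u_0=2$ and $u_1=P-2$, so $u_j\to\infty$. The same computation applies to $\langle t^j\varepsilon,\varepsilon^\vee\rangle$, which gives (i). ∎

**1.B.2. Proposition.—** *Let $\theta_0$ and $\gamma$ be roots.*

*(i) The coroots of the roots contained in $\theta_0$ span $\bigoplus_s\mathbf Q\alpha_s^\vee$.*

*(ii) The integers $\langle\gamma,\varepsilon^\vee\rangle$, for $\varepsilon\subset\theta_0$, are unbounded.*

*(iii) Some $W$-translate of $\gamma$ is contained in $\theta_0$.*

*Proof.—* Let $Y(\theta)$ be the span of the coroots of the roots in $\theta$. Choose $\theta\subset\theta_0$ such that $Y=Y(\theta)$ has minimal dimension. For all $\varepsilon\subset\theta$ we then have $Y(\varepsilon)=Y$. Since $\varepsilon^\vee\in Y$, we also have $Y(-\varepsilon)=s_\varepsilon Y=Y$.

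Let $\alpha$ be any root. Suppose first that its pairings with the $\varepsilon^\vee$, for $\varepsilon\subset\theta$, are bounded. Choose disjoint roots $\theta_1,\theta_2\subset\theta$. By 1.B.1 (ii), $\alpha$ vanishes on $Y(\theta_1)=Y$. Suppose next that these pairings are unbounded. Then $\alpha$ does not cross some $\varepsilon\subset\theta$, so one of $\pm\alpha$ lies in one of $\pm\varepsilon$, and $\alpha^\vee\in Y$.

Thus each simple root either vanishes on $Y$ or has its coroot in $Y$. Since $A$ is indecomposable, the same alternative holds for all simple roots. The first is excluded by $\langle\theta,\theta^\vee\rangle=2$, and (i) follows. No root then vanishes on $Y$, and (ii) follows.

By (ii), some $\varepsilon\subset\theta_0$ is not crossed by $\gamma$. Then one of the four translates $\pm\gamma,\pm s_\varepsilon\gamma$ lies in $\varepsilon$. This proves (iii). ∎

### 1.C. Separated pairs

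**1.C.1. Lemma.—** *Let $\alpha\supset\psi\supset\psi'\supset\varphi$ be roots with $\langle\psi,\psi'^\vee\rangle\ge8$. Then $\langle\alpha,\varphi^\vee\rangle\ge2$.*

*Proof.—* We first claim that for any roots $\gamma\supset\delta$ and any chamber $w$,
$$2\gamma(w)\ge\langle\gamma,\delta^\vee\rangle\,\delta(w).\tag{1}$$
We may assume $\gamma\ne\delta$. Put $f=2\gamma-\langle\gamma,\delta^\vee\rangle\delta$, so that $\langle f,\delta^\vee\rangle=0$ and $\langle f,\gamma^\vee\rangle\le0$. The function $f$ is positive on the non-empty strip $\gamma\cap-\delta$. If $w\in\delta$, replace $w$ by $s_\delta w$, which does not change $f(w)$. If $w\notin\gamma$, replace $w$ by $s_\gamma w$, which does not increase $f(w)$. Each replacement decreases the distance to a fixed chamber of the strip. So the process ends in the strip, and (1) follows.

Now take $w\in s_\varphi(-\alpha)\subset\varphi$. Then $\alpha(w)<\langle\alpha,\varphi^\vee\rangle\varphi(w)$. On the other hand, (1) gives
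$$\alpha(w)\ge\tfrac12\psi(w)\ge2\psi'(w)\ge\varphi(w)>0.$$
Hence $\langle\alpha,\varphi^\vee\rangle>1$. ∎

**1.C.2. Definition.—** *For roots $\theta\supsetneq\theta'$, we write $\theta\gg\theta'$ if:*

*(S1) no root crosses both $\theta$ and $\theta'$;*

*(S2) $[U_\gamma,U_\delta]=1$ whenever $\gamma\supset\theta$ and $\delta\subset\theta'$.*

This relation is $W$-invariant. Condition (S1) is the strong separation used for cube complexes in [CS11].

**Theorem.—** *For every root $\theta$ there is a root $\theta'$ with $\theta\gg\theta'$.*

*Proof.—* We first find a nested pair satisfying (S1) inside any given root. By 1.B.2 (i), that root contains a chain $\theta_1\supset\dots\supset\theta_r$ whose coroots form a basis. By (R1), the roots crossing all the $\theta_i$ define only finitely many linear forms on the coroot space. By 1.B.2 (ii), we can prolong the chain so that each of these forms has absolute value at least $4$ on the coroot of some member. Then no root crosses all members. A root crossing the first and the last member would cross all of them, so these two satisfy (S1).

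Using this and 1.B.1 (i), choose
$$\theta\supset\psi_1\supset\psi_1'\supset\eta\supset\eta'\supset\psi_2\supset\psi_2'=\theta'$$
such that $(\eta,\eta')$ satisfies (S1), $\langle\psi_1,\psi_1'^\vee\rangle\ge8$ and $\langle\psi_2',\psi_2^\vee\rangle\ge8$. Then $(\theta,\theta')$ satisfies (S1).

Let $\gamma\supset\theta$ and $\delta\subset\theta'$, and suppose that $\varphi=a\gamma+b\delta$ is a root with $a,b\ge1$. By (R1), $\langle\varphi,\gamma^\vee\rangle$ and $\langle\varphi,\delta^\vee\rangle$ are positive, hence so are $\langle\gamma,\varphi^\vee\rangle$ and $\langle\delta,\varphi^\vee\rangle$. From $2=a\langle\gamma,\varphi^\vee\rangle+b\langle\delta,\varphi^\vee\rangle$ we get
$$a=b=\langle\gamma,\varphi^\vee\rangle=\langle\delta,\varphi^\vee\rangle=1.\tag{2}$$

We have $\gamma\supset\varphi\supset\delta$, and $\varphi$ does not cross both $\eta$ and $\eta'$. Hence $\varphi\subset\eta$ or $\varphi\supset\eta'$. In the first case 1.C.1 gives $\langle\gamma,\varphi^\vee\rangle\ge2$. In the second case it applies to $-\delta\supset-\psi_2'\supset-\psi_2\supset-\varphi$ and gives $\langle\delta,\varphi^\vee\rangle\ge2$. Both contradict (2), so (S2) follows from (G1). ∎

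**1.C.3. Lemma.—** *Let $\theta\gg\theta'$ and let $\gamma$ be a root.*

*(i) If both $\pm\gamma$ meet $\theta'$, or if the wall of $\gamma$ borders a chamber of $\theta'$, then one of $\pm\gamma$ is contained in $\theta$.*

*(ii) If both $\pm\gamma$ meet $-\theta$, or if the wall of $\gamma$ borders a chamber of $-\theta$, then one of $\pm\gamma$ contains $\theta'$.*

*Proof.—* Suppose that both $\pm\gamma$ meet $\theta'$. If both also met $-\theta$, then $\gamma$ would cross $\theta$ and $\theta'$. So one of them lies in $\theta$. If the wall borders a chamber of $\theta'$, then either both $\pm\gamma$ meet $\theta'$, or $\gamma=\pm\theta'$. This proves (i). Only (S1) was used, and the same argument for $-\theta'\supset-\theta$ proves (ii). ∎

## 2. Intersection theorem

We first study a game on pairs of roots. We then play it in the building $X$ to intersect conjugates of the groups $K_\theta$.

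### 2.A. A game on pairs of roots

**2.A.1.** For a chamber $w$ and a root $\beta$, put
$$\mathcal P(w,\beta)=\{\text{roots }\gamma:\ w\in\gamma\subset\beta\},\qquad d(w,\beta)=|\mathcal P(w,\beta)|.$$
We call $d(\beta)=d(1,\beta)$ the *depth* of $\beta$. It counts the roots dominated by $\beta$ in the sense of Brink and Howlett [BH93]. It has the following properties.

- The number $d(w,\beta)=d(w^{-1}\beta)$ is finite, and it is positive exactly when $w\in\beta$.
- The difference $d(ws,\beta)-d(w,\beta)$ lies in $\{-1,0,1\}$. It equals $-1$ exactly when $w\alpha_s\subset\beta$.
- Two members of $\mathcal P(w,\beta)$ are nested or cross. By 1.A.3 and Dilworth's theorem, $\mathcal P(w,\beta)$ is a union of at most $D$ chains.

We now fix some data. Translate a pair $\theta\gg\theta'$ so that $1\in\theta\setminus\theta'$, and put $\varepsilon_1=-\theta$ and $\varepsilon_2=\theta'$. These roots are disjoint, neither contains $1$, and no root crosses both. For $j=1,2$ choose
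$$\varepsilon_j\gg\varepsilon_j'\gg\varepsilon_j''\gg\varepsilon_j'''\quad\text{and}\quad z_j\in\varepsilon_j'''.$$
Put $\rho=\max_j\ell(z_j)$. Then:

$(*)$ *A root $\beta$ containing the ball of radius $\rho$ about $1$ contains $\varepsilon_1$ or $\varepsilon_2$.*

Otherwise both $\pm\beta$ would meet both $\varepsilon_j$, and $\beta$ would cross both. Note that $(*)$ applies whenever $d(\beta)>\rho$.

**2.A.2.** A *position* of the game is a pair of roots $(\beta_1,\beta_2)$. In one *move* we choose $s\in S$ and an *active* index $i$, and $\beta_i$ is replaced by $s\beta_i$. An opponent then either applies $s$ to the other root or leaves it unchanged.

**Lemma.—** *There is an integer $n_0$ with the following property. From any position with $d(\beta_1)>\rho$, there is a sequence of at most $n_0$ moves with active index $1$ which strictly increases both $d(\beta_1)$ and $d(\beta_1)+d(\beta_2)$, whatever the opponent does.*

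*Proof.—* By $(*)$, choose $j$ with $\varepsilon_j\subset\beta_1$. We will play a reduced word of a suitable $z\in\varepsilon_j'$. This turns $\beta_1$ into $z^{-1}\beta_1$.

Consider the $\ell(z)$ roots $\gamma$ containing $z$ but not $1$. At most $\rho$ of them contain $z_j$. For each of the others, both $\pm\gamma$ meet $\varepsilon_j'$. Since $1\notin\varepsilon_j$, Lemma 1.C.3 then gives $\gamma\subset\varepsilon_j\subset\beta_1$. Hence
$$d(z^{-1}\beta_1)\ge d(\beta_1)+\ell(z)-2\rho\qquad(z\in\varepsilon_j').\tag{3}$$

Call $z\in W$ *bad* if, for some reduced word of $z$ and some replies of the opponent, the second root ends with depth at most $d(\beta_2)-\ell(z)+2\rho$. We count the bad elements of length at most $M$.

Say that $v$ is *descending* for a root $\beta$ if $d(\cdot,\beta)$ drops at each step of some minimal gallery from $1$ to $v$. The roots containing $1$ but not $v$ then form a lower set of $\mathcal P(1,\beta)$ for inclusion. This set determines $v$, and is itself determined by the sizes of its intersections with $D$ chains. So at most $(M+1)^D$ elements of length at most $M$ are descending for $\beta$.

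If $z$ is bad, the depth of the second root drops at all but at most $2\rho$ of the moves. Thus $z=v_0t_1v_1\cdots t_ev_e$, where $e\le2\rho$, $t_i\in S$, and each $v_i$ is descending for the second root at that moment. That root is determined by the preceding factors and by the replies to the preceding $t_i$. The number of bad elements of length at most $M$ is therefore at most
$$(2\rho+1)(2r)^{2\rho}(M+1)^{D(2\rho+1)}.$$
This bound is polynomial in $M$ and independent of the position.

The set $\varepsilon_j'$ has exponential growth, because $W$ is the union of $\varepsilon_j'$ and its mirror image. So for some $n_0$ independent of the position, it contains an element $z$ of length at most $n_0$ which is not bad. By (3), playing $z$ increases the sum of the depths. Since the opponent may leave $\beta_2$ unchanged, we have $\ell(z)>2\rho$. So $d(\beta_1)$ increases too. ∎

**2.A.3. Proposition.—** *Let $R=\rho+2n_0+2$. From any position with both depths at least $R$, we can play so that both depths stay positive at every move and tend to infinity.*

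*Proof.—* We play in rounds given by 2.A.2, each time making the root of smaller depth active. Let $\mu_t$ and $\Sigma_t$ be the minimum and the sum of the depths after $t$ rounds. As long as $\mu_t>\rho$, the next round is defined, and
$$\Sigma_{t+1}\ge\Sigma_t+1,\qquad\mu_{t+1}\ge\min\big(\mu_t+1,\ \tfrac12\Sigma_t-n_0\big).$$
By induction $\Sigma_t\ge2R+t$ and $\mu_t\ge R-n_0-1+t/2>\rho+n_0$. During the next round both depths are at least $\mu_t-n_0$. ∎

### 2.B. Playing in the building

For a root $\theta$ put
$$K_\theta=\langle U_\gamma:\gamma\subset\theta\rangle.$$
Fix roots $\theta\gg\theta'$ with $1\notin\theta$, and put $K=K_\theta$. Then $K\subset B_-$. By 1.B.2 (iii), every $K_\varepsilon$ contains a conjugate of $K$, and $K$ contains a conjugate of every root group. The root $\theta'$ contains an infinite descending chain of roots, so we may fix $w_0$ with $d(w_0,\theta')\ge R$.

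**Theorem.—** *If $g\in\Lambda$ fixes the chamber $w_0B$, then $K\cap gKg^{-1}$ contains a conjugate of $K$.*

*Proof.—* Let $L$ be the distance from $B_-$ to $gB_-$ in $X_-$, and put $L'=L+\ell(w_0)$.

*Step 1: the game.* A *state* is a pair $(w_1,w_2)$ of elements of $W$ such that
$$a_1w_1B=g\,a_2w_2B\quad\text{for some }a_1,a_2\in K.\tag{4}$$
We attach to it the position $(w_1^{-1}\theta',w_2^{-1}\theta')$. By hypothesis $(w_0,w_0)$ is a state.

Let $w\in\theta'$ and $s\in S$. One of $\pm w\alpha_s$ lies in $\theta$, by 1.C.3. So by (G2), the $s$-panel of $wB$ is contained in $KwB\cup KwsB$.

Now take a state with $w_1,w_2\in\theta'$. The chamber $a_1w_1sB$ lies in the $s$-panel of $ga_2w_2B$. Hence $(w_1s,w_2)$ or $(w_1s,w_2s)$ is a state. The same holds with the indices exchanged. So while both depths are positive, each of our moves leads to a state, for some reply of the opponent. By 2.A.3 we reach a state in which both depths exceed $D(L'+\rho+1)$.

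*Step 2: a separated chain.* In this state $\mathcal P(w_1,\theta')$ contains a chain $\gamma_1\supsetneq\dots\supsetneq\gamma_{L'+\rho+1}$. Put $\zeta=\gamma_{L'+1}$. Counting separating walls shows that $\zeta$ contains no chamber of length at most $L'$, and that it contains the ball of radius $\rho$ about $w_1$. By $(*)$ we have $w_1\varepsilon_j\subset\zeta$ for some $j$.

Let $\zeta_0,\zeta_1,\zeta_2,\zeta_3$ be the translates by $w_1$ of $\varepsilon_j,\varepsilon_j',\varepsilon_j'',\varepsilon_j'''$. Play a reduced word of $z_j$ with active index $1$. Both depths stay positive, since there are at most $\rho$ moves. The new state, again written $(w_1,w_2)$, satisfies
$$\theta'\supset\zeta_0\gg\zeta_1\gg\zeta_2\gg\zeta_3\ni w_1,\qquad w_2\in\theta',$$
and $\zeta_0$ contains no chamber of length at most $L'$.

With $a_1,a_2$ as in (4), put $h=a_1^{-1}ga_2$. Then $hw_2B=w_1B$, and $K\cap hKh^{-1}$ is conjugate to $K\cap gKg^{-1}$. Since $K_{\zeta_3}\subset K$, it is enough to prove that $K_{\zeta_3}\subset hKh^{-1}$.

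*Step 3: the negative building.* Let $H=\langle U_\gamma:\gamma\supset\zeta_2\rangle$. This group fixes $w_1B$, and it centralizes $K_{\zeta_3}$ by (S2).

Since $K\subset B_-$, there is a gallery $B_-=c_0,\dots,c_L=hB_-$ in $X_-$. We claim that $c_i\in Hy_iB_-$ for some $y_i\in W$ of length at most $i$. Suppose this holds for some $i<L$, and let $s$ be the type of the next step. Since $y_i\notin\zeta_0$, Lemma 1.C.3 shows that one of $\pm y_i\alpha_s$ contains $\zeta_1$. Its root group lies in $H$, so (G2) gives the claim for $i+1$.

Thus $h=u\dot yb$, where $u\in H$, $b\in B_-$, and $\dot y$ lifts an element $y\in W$ of length at most $L$. We have $bw_2B=y^{-1}w_1B$. By (G3),
$$w_1=yw_2\quad\text{and}\quad b\in B_-\cap w_2Bw_2^{-1}.$$

The chambers $y\notin y\theta'$ and $yw_0\in y\theta'$ have length at most $L'$, so they lie outside $\zeta_0$. By 1.C.3, one of $\pm y\theta'$ contains $\zeta_1$. Since $w_1\in y\theta'\cap\zeta_1$, we obtain
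$$y\theta'\supset\zeta_1.\tag{5}$$

*Step 4: factoring $b$.* Take a minimal gallery $1=x_0,\dots,x_l=w_2$. Let $\delta_i$ be the root containing $x_i$ but not $x_{i-1}$, and let $x_e$ be the first chamber of the gallery in $\theta'$. By (G3) we can write $b=b_1b_2t$ with
$$b_1\in U_{\delta_1}\cdots U_{\delta_e},\qquad b_2\in U_{\delta_{e+1}}\cdots U_{\delta_l},\qquad t\in T.$$

For $i>e$, the wall of $\delta_i$ borders $x_i\in\theta'$. So one of $\pm\delta_i$ lies in $\theta$, and it is $\delta_i$ because $1\notin\theta$. Hence $b_2\in K$.

For $i\le e$, the wall of $y\delta_i$ borders $yx_{i-1}$, which lies outside $\zeta_1$ by (5). So one of $\pm y\delta_i$ contains $\zeta_2$, and it is $y\delta_i$ because $w_1\in y\delta_i\cap\zeta_2$. Hence $u'=u\dot yb_1\dot y^{-1}$ lies in $H$.

Since $T$ normalizes $K$, we get $hKh^{-1}=u'K_{y\theta}u'^{-1}$. By (5) we have $K_{\zeta_3}\subset K_{y\theta}$, and $u'$ centralizes $K_{\zeta_3}$. Therefore $K_{\zeta_3}\subset hKh^{-1}$. ∎

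## 3. Simplicity theorem

We combine the intersection theorem with the transitivity of normal subgroups. We keep $\theta,\theta',K$ and $w_0$ as in 2.B.

### 3.A. Transitivity

A type-preserving action on a building is *Weyl-transitive* if it is transitive on the ordered pairs of chambers at each given $W$-distance. This holds for $\Lambda$ acting on $X$. The next lemma is Tits's classical argument for $BN$-pairs, in the form needed for $\Lambda'$.

**Lemma.—** *Let a group act Weyl-transitively on a thick building with irreducible Weyl group. Then a normal subgroup $N$ acts trivially or is transitive on the chambers.*

*Proof.—* Let $E$ be the set of $w\in W$ such that some pair, hence every pair, of chambers at distance $w$ lies in one $N$-orbit. Put $J=E\cap S$.

Let $c,c'$ be at distance $w\in E$, with $\ell(sw)<\ell(w)$. By thickness the $s$-panel of $c$ contains another chamber at distance $w$ from $c'$, so $s\in J$. This panel also contains a chamber at distance $sw$ from $c'$, so $sw\in E$. By induction $E\subset\langle J\rangle$.

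If $J$ is empty or equal to $S$, we are done. Otherwise choose non-commuting $s\in J$ and $t\in S\setminus J$. Take $x\in N$ with $xc$ at distance $s$ from $c$, and take $c_1$ at distance $t$ from $c$. Then $c_1$ and $xc_1$ are at distance $tst\notin\langle J\rangle$, a contradiction. ∎

### 3.B. Proof of Theorem A

**3.B.1. Lemma.—** *Let $N$ be a chamber-transitive subgroup of $\Lambda$, and let $K_1,\dots,K_e$ be conjugates of $K$. Then some conjugate $K_0$ of $K$ is contained in an $N$-conjugate of each $K_i$.*

*Proof.—* By induction it is enough to treat $e=2$. Write $K_i=g_iKg_i^{-1}$, and choose $x\in N$ with $xg_2w_0B=g_1w_0B$. Theorem 2.B, applied to $g_1^{-1}xg_2$, shows that $K_1\cap xK_2x^{-1}$ contains a conjugate of $K$. ∎

**3.B.2.** *Normal subgroups of $\Lambda$.* Let $N$ be normal in $\Lambda$ and not central. It is chamber-transitive by (G4) and 3.A.

By Theorem 1.C.2, each of the $2r$ groups $U_{\pm\alpha_s}$ centralizes some $K_\varepsilon$, hence some conjugate of $K$. By 3.B.1, there is a single conjugate $K_0$ whose image in $\Lambda/N$ commutes with the images of all these groups. So this image is central. But $K_0$ contains a conjugate of every root group. Hence all root groups have central image, and $\Lambda/N$ is abelian. This proves that $N\supset\Lambda'$.

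The group $\Lambda/\Lambda'$ is generated by the images of the $r$ groups $U_{\alpha_s}$, which gives the bound on the index. These images are trivial if $|k|\ge4$, since $\mathrm{SL}_2(k)$ is then perfect. This proves Theorem A for $|k|\ge4$.

**3.B.3.** *The two smallest fields.* Let $|k|\le3$. Then $Z$ is finite, and $\Lambda'$ is finitely generated since it has finite index. The group $\Lambda$ is not solvable, because $W$ is not. So $[\Lambda',\Lambda']$ is not central, and it equals $\Lambda'$ by 3.B.2.

Each $W$-orbit of roots is symmetric, and is infinite by 1.B.2 (iii). Hence each $B\cap wBw^{-1}$ contains a conjugate of every root group, so it maps onto $\Lambda/\Lambda'$. It follows that $\Lambda'$ is Weyl-transitive.

Let $N$ be a normal subgroup of $\Lambda'$ not contained in $Z$. It is chamber-transitive by 3.A. Consider the elements of $\Lambda'$ which centralize some conjugate of $K$. They generate a normal subgroup of $\Lambda$. This subgroup is infinite, because the infinite group $\langle U_\gamma:\gamma\supset\theta\rangle$ centralizes $K_{\theta'}$. So it equals $\Lambda'$, and finitely many of these elements generate $\Lambda'$.

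By 3.B.1, there is therefore a conjugate $K_0$ of $K$ such that $K_0\cap\Lambda'$ has central image in $\Lambda'/N$. Since $\Lambda=\Lambda'K_0$, the normal closure of $K_0\cap\Lambda'$ in $\Lambda'$ is normal in $\Lambda$. It is infinite, so it equals $\Lambda'$. Thus $\Lambda'/N$ is abelian, and $N=\Lambda'$.

Hence $\Lambda'/(Z\cap\Lambda')$ is simple and non-abelian, and $Z(\Lambda')=Z\cap\Lambda'$. ∎

## 4. Linearity theorem

We first show that conditions (a) and (b) of Theorem B are necessary. Assuming them, we then show that linearity is equivalent to (c).

### 4.A. Necessity of (a) and (b)

In a linear group, chains of centralizers have bounded length, since centralizers are cut out by subalgebras of the matrix algebra.

**4.A.1.** *Rank at least three.* Suppose that $\Lambda/Z$ is linear. Choose a root $\theta$ such that the centralizer of $K_\theta$ in $\Lambda/Z$ is maximal. Then $K_\varepsilon$ has the same centralizer for all $\varepsilon\subset\theta$. By 1.C.2, this centralizer contains the image of $U_\varepsilon$ for all $\varepsilon\subset\theta$. So $K_\theta$ is abelian modulo $Z$. This contradicts (G5), since $\theta$ contains two disjoint roots.

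**4.A.2.** *Commutation in rank two.* From now on $r=2$. The simple roots are $\alpha_0$ and $\alpha_1$, with $\langle\alpha_1,\alpha_0^\vee\rangle=-m$, $\langle\alpha_0,\alpha_1^\vee\rangle=-n$ and $mn\ge5$. The roots are the $\pm\beta_j$ for $j\in\mathbf Z$, where
$$\beta_j\subsetneq\beta_{j+1},\qquad\beta_{-1}=-\alpha_1,\qquad\beta_0=\alpha_0.$$
Put $V=\langle U_{\beta_j}:j\in\mathbf Z\rangle$. This group meets $Z$ trivially, since any finitely many $\beta_j$ have a common chamber. The following is a special case of [Mor87] and [BP95].

**Lemma.—** *The group $V$ is abelian if $\min(m,n)\ge2$ or if $mn=0$ in $k$. Otherwise $[U_{\beta_{j-1}},U_{\beta_{j+1}}]=U_{\beta_j}$ for all $j$ of one parity, and all other pairs $U_{\beta_i},U_{\beta_{i'}}$ commute.*

*Proof.—* Fix $j$ and put $u_d=\langle\beta_{j+d},\beta_j^\vee\rangle$. We have $u_{-d}=u_d$, $u_0=2$, $u_1\in\{m,n\}$ and $u_{d+2}=(mn-2)u_d-u_{d-2}$. Hence $u_d\ge2$ for $d\ne\pm1$.

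The derivation of (2) applies to any two distinct nested roots. So a non-trivial commutator can only come from a relation $\beta_{j-1}+\beta_{j+1}=\beta_j$. This relation holds exactly when $u_1=1$.

Say $n=1$. Up to the action of $W$, the relation is $\alpha_0+(\alpha_1+(m-1)\alpha_0)=\alpha_1+m\alpha_0$. For $l=m-1$ and $l=m$, the integral root vector of $\alpha_1+l\alpha_0$ is $\pm(\operatorname{ad}e_0)^le_1/l!$. So the structure constant is $\pm m$. ∎

If $V$ is not abelian, the centralizers in $\Lambda/Z$ of the groups $\langle U_{\beta_i}:i\ge j\rangle$ form an infinite chain. So $\Lambda/Z$ is not linear.

**Remark.—** The simplicity criterion of [CR12] requires $V$ to be non-abelian. When it is applied to a matrix with an entry $-1$, one must therefore assume that $p\nmid mn$.

**4.A.3.** *Infinite fields.* Suppose that $V$ is abelian, $k$ is infinite and $\Lambda/Z$ is linear. Let $\mathcal V_e$ be the Zariski closure of $\langle U_{\beta_1},\dots,U_{\beta_e}\rangle$. For some $e$ we have $\dim\mathcal V_e=\dim\mathcal V_{e+1}$. Then $\mathcal V_e$ has finite index in $\mathcal V_{e+1}$, so it contains an element $x\ne1$ of $U_{\beta_{e+1}}$.

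Since $\det A\ne0$ and $k$ is infinite, for each $1\le j\le e$ there is $t_j\in T$ with $\beta_j(t_j)=1\ne\beta_{e+1}(t_j)$. Consider the morphism $v\mapsto[t_e,[\dots,[t_1,v]\dots]]$. It restricts to an endomorphism of $V$, which acts on $U_{\beta_i}$ as multiplication by $\prod_j(\beta_i(t_j)-1)$. So it is trivial on $\mathcal V_e$ but not at $x$, a contradiction.

Thus (a) and (b) are necessary. We assume them from now on, so $k=\mathbf F_q$ and $V$ is abelian.

### 4.B. The linear examples

Assume (c). Define automorphisms of $\mathbf F_q$ by $\chi(a)=a^{p^{-i}}$ and $\sigma(a)=a^{p^{i-j}}$. Then (c) says that for $\lambda\in\mathbf F_q^\times$,
$$\chi(\lambda^m)=\lambda\,\sigma^{-1}(\lambda),\qquad\lambda^n=\chi(\lambda)\,\sigma\chi(\lambda).\tag{6}$$
Let $\mathcal R=\mathbf F_q[\pi,\pi^{-1}]$ be the ring of twisted Laurent polynomials, with $\pi a=\sigma(a)\pi$. It is free of finite rank over a central Laurent polynomial ring, so $\mathrm{GL}_2(\mathcal R)$ is linear.

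Put $M_\nu=T\langle U_{\pm\alpha_\nu}\rangle$ for $\nu=0,1$. Every root is uniquely of the form $w\alpha_\nu$, so all root groups are defined by conjugation in $M_0*_TM_1$. Tits's presentation [Tit87, 3.6] describes $\Lambda$ as the quotient of this amalgam by the commutation relations. Here they say that the $U_{\beta_l}$ commute with one another, and likewise the $U_{-\beta_l}$.

Let $\omega=\begin{pmatrix}0&1\\\pi&0\end{pmatrix}$. Map the copy of $\mathrm{SL}_2(\mathbf F_q)$ attached to $\alpha_0$ into $\mathrm{GL}_2(\mathcal R)$ by inclusion, and the copy attached to $\alpha_1$ by $g\mapsto\omega\chi(g)\omega^{-1}$. The elements of parameter $a$ in $U_{\alpha_0}$ and $U_{\alpha_1}$ go to the elementary matrices $E_{12}(a)$ and $E_{21}(\pi\chi(a))$. Moreover
$$\alpha_0^\vee(\lambda)\mapsto\operatorname{diag}(\lambda,\lambda^{-1}),\qquad\alpha_1^\vee(\lambda)\mapsto\operatorname{diag}(\chi(\lambda)^{-1},\sigma\chi(\lambda)).$$
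By (6), these commuting tori act on the images of the $U_{\pm\alpha_\nu}$ through the required characters. So we have a homomorphism on $M_0*_TM_1$. It sends $U_{\beta_l}$ onto $E_{12}(\mathbf F_q\pi^l)$ and $U_{-\beta_l}$ onto $E_{21}(\mathbf F_q\pi^{-l})$. Hence it induces $\iota:\Lambda\to\mathrm{GL}_2(\mathcal R)$.

The matrices of $\iota(B)$ involve no negative power of $\pi$, so $\iota(B)\ne\iota(\Lambda)$. Thus $\ker\iota$ is not chamber-transitive, and it lies in $Z$ by 3.A. So $\Lambda/Z$ is the quotient of the linear group $\iota(\Lambda)$ by a finite normal subgroup, and it is linear.

### 4.C. Necessity of (c)

Assume that $\Lambda/Z$ is linear over an algebraically closed field. This field has characteristic $p$, because $V$ is infinite abelian of exponent $p$. Condition (c) is empty for $q=2$, so let $q\ge3$. The building $X$ is a $(q+1)$-regular tree. Let $G$ be the closure of $\Lambda/Z$ in $\operatorname{Aut}(X)$. It is compactly generated.

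**4.C.1.** *The group $G$ is non-discrete and topologically simple.* By (G2), every edge of $X$ has the form $vwB$ with $v\in V$. Since $V$ is abelian, $U_{\beta_j}$ fixes this edge as soon as $w\in\beta_j$. So $U_{\beta_j}\to1$ as $j\to\infty$, and $G$ is not discrete.

A non-trivial closed normal subgroup of $G$ is chamber-transitive by 3.A, so the quotient is profinite. Every element of a root group has conjugates tending to $1$, hence has trivial image in this quotient. So the quotient is trivial.

**4.C.2.** *The group $G$ is algebraic.* We follow [Rém04, Sect. 3] and use two results.

- **Commensurator super-rigidity** (Bonvin's appendix to [Rém04]). Let $\Gamma$ be a lattice of a second countable locally compact group, and let $\Gamma\subset\Lambda_0\subset\operatorname{Comm}(\Gamma)$. Let $\mathbf H$ be a connected adjoint simple group over a local field $F$. A homomorphism $\Lambda_0\to\mathbf H(F)$ with Zariski dense image, unbounded on $\Gamma$, extends continuously to the closure of $\Lambda_0$.
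- **[CSt15, Corollaries 1.3 and 1.4].** Let $G$ be non-discrete, compactly generated, topologically simple, totally disconnected and locally compact, with a faithful continuous linear representation over a local field. Then $G\simeq\mathbf G(F')/\text{center}$, where $\mathbf G$ is simply connected, absolutely almost simple and isotropic over a local field $F'$ of the same characteristic.

The image $\Gamma$ of $B_-$ is a lattice of $G$ commensurated by $\Lambda/Z$ [Rém04, 1.C.1]. By (G5) it contains a non-abelian free group. Let $\Lambda_0$ be the intersection of $\Lambda/Z$ with the identity component of its Zariski closure. A non-abelian free subgroup of $\Gamma\cap\Lambda_0$ embeds in the adjoint semisimple quotient of this component. So in some simple factor $\mathbf H$, an element of $\Gamma\cap\Lambda_0$ has infinite order. In characteristic $p$, such an element has an eigenvalue which is not a root of unity.

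Since $\Lambda_0$ is finitely generated, its image and this eigenvalue are defined over a finitely generated field. By [Tit72, Lemma 4.1], this field embeds in a local field $F$ in which the eigenvalue has absolute value different from $1$. The closure of $\Lambda_0$ is $G$ by 4.C.1. Super-rigidity now gives a non-trivial, hence injective, continuous homomorphism $G\to\mathbf H(F)$. Therefore $G\simeq\mathbf G(F')/\text{center}$ as above.

**4.C.3.** *Identification of $\mathbf G$.* The maximal compact subgroups of $G$ are the vertex stabilizers, and they form two conjugacy classes. So $\mathbf G$ has $F'$-rank one. Both in $X$ and in the Bruhat–Tits tree, two vertices are adjacent exactly when the intersection of their stabilizers is a maximal subgroup of each. So the two trees are equivariantly isomorphic.

Let $\xi$ be the end common to all the $\beta_j$, and let $\mathbf U$ be the unipotent radical of its stabilizer. Let $\tau\in\Lambda$ lift the translation $\beta_j\mapsto\beta_{j+2}$. By 4.C.1, conjugation by $\tau$ contracts $V$, so $V\subset\mathbf U(F')$. By (G2) and compactness of edge stabilizers, the closure of $V$ is transitive on the ends other than $\xi$. The group $\mathbf U(F')$ is closed and acts freely on these ends. So it is the closure of $V$, and it is abelian.

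We now use the classification over local fields [Tit79, §4]. The rank one groups with abelian $\mathbf U(F')$ are $\mathrm{SL}_2(\Delta)$, for a central division algebra $\Delta$, and $\mathrm{Spin}_5$ of Witt index one. The remaining rank one groups are unitary groups of absolute type $A_2$, $A_3$, $C_3$, $D_4$ or $D_5$, with non-abelian $\mathbf U$. The tree of $\mathrm{Spin}_5$ is not regular. Hence $G\simeq\mathrm{PSL}_2(\Delta)$, where $\Delta=\mathbf F_q(\!(\pi)\!)$ with $\pi a=\sigma(a)\pi$ for some automorphism $\sigma$ of $\mathbf F_q$.

**4.C.4.** *Recovering $m$ and $n$.* Let $x_0,x_1$ be the vertices of the standard edge, and let $\mathcal E_\nu$ be the set of the $q$ other edges at $x_\nu$. Let $I_\nu$ be the stabilizer of the standard edge in the group generated by the pro-$p$ subgroups of $G_{x_\nu}$.

The group $G_{x_\nu}$ is the product of the image of $M_\nu$ with a normal pro-$p$ subgroup [Rém04, 1.B.1]. So $I_\nu$ is generated by $\alpha_\nu^\vee(\mathbf F_q^\times)$ and a normal pro-$p$ subgroup. Use $U_{\alpha_0}$ and $U_{\alpha_1}$ to put coordinates on $\mathcal E_0$ and $\mathcal E_1$. Then $I_0$ and $I_1$ act on these two sets by affine maps. The pairs of linear parts are, respectively,
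$$(\lambda^2,\lambda^{-m})\quad\text{and}\quad(\lambda^{-n},\lambda^2),\qquad\lambda\in\mathbf F_q^\times.$$

In $\mathrm{PSL}_2(\Delta)$, use instead the coordinates given by $E_{12}(y)$ and $E_{21}(y\pi)$. The corresponding tori consist of the matrices $\operatorname{diag}(a,a^{-1})$ and $\operatorname{diag}(\sigma^{-1}(a)^{-1},a)$. The pairs of linear parts are now
$$\big(a^2,(a\,\sigma(a))^{-1}\big)\quad\text{and}\quad\big((a\,\sigma^{-1}(a))^{-1},a^2\big),\qquad a\in\mathbf F_q^\times.$$

In either description, the translations of $\mathcal E_\nu$ form the unique Sylow $p$-subgroup of the group induced by $I_\nu$. The conjugation action of $I_\nu$ on them generates the ring $\mathbf F_q$, since every element of $\mathbf F_q$ is a sum of squares. So the two ways of measuring linear parts on $\mathcal E_\nu$ differ by a field automorphism $\kappa_\nu$.

Compare the two lists for $I_0$. For each $\lambda$ there is $a$ with $\lambda=\pm\kappa_0(a)$ and $\lambda^m=\kappa_1(a\sigma(a))$. The sign does not affect $a\sigma(a)$. Putting $\kappa=\kappa_1\kappa_0^{-1}$ and arguing in the same way for $I_1$, we get
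$$\lambda^m=\kappa(\lambda)\,(\kappa\sigma)(\lambda),\qquad\lambda^n=\kappa^{-1}(\lambda)\,(\kappa\sigma)^{-1}(\lambda).$$
Writing $\kappa(\lambda)=\lambda^{p^i}$ and $\kappa\sigma(\lambda)=\lambda^{p^j}$ gives (c). This proves Theorem B. ∎
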